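# Small points in $p$-adic Lie extensions and the Bogomolov property for Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in a $p$-adic Lie extension of a number field, every point of sufficiently small Weil or Néron–Tate height has a multiple defined over one fixed number field. The only hypothesis is that inertia above $p$ spans the Lie algebra. For semisimple representations there are no small non-torsion points at all. This proves the $\lambda$-adic conjecture of Amoroso and Terracini for every eigenform and every place. We also prove David's conjecture for all abelian varieties with a supersingular prime, and Rémond's conjecture on small points for division by any finite set of primes (for abelian varieties, assuming Mumford–Tate). Finally, Lehmer's conjecture holds in the torsion field of every abelian variety.

## 1. Introduction

Throughout, $K$ is a number field. The letter $X$ denotes either $\mathbb G_m$ with the Weil height $h$, or an abelian variety over $K$ with the Néron–Tate height $\hat h$ of an ample symmetric line bundle.

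We say that $X(\Omega)$ has property (B) if the heights of its non-torsion points are bounded below by a positive constant. A field $\Omega\subset\overline{\mathbb Q}$ has (B) if $\mathbb G_m(\Omega)$ does. It has **(B⁺)** if $X(\Omega')$ has (B) for every finite extension $\Omega'/\Omega$ and every $X$ defined over $\Omega'$. We write $K(\rho)$ for the field cut out by a representation $\rho$ of $G_K$.

Three conjectures organize the subject (see [Te] for a survey).

1. **Amoroso–Terracini** [AT]. Let $f$ be a cuspidal eigenform. Then (a) $\mathbb Q(\rho_{f,\lambda})$ has (B) for every finite place $\lambda$ of the coefficient field, and (b) so does the field $\mathbb Q(\hat\rho_f)$ of the adelic representation.
2. **David.** The field $K(A_{\rm tors})$ has (B) for every abelian variety $A/K$. The same is expected of $A(K(A_{\rm tors}))$.
3. **Rémond** [Ré]. Let $\Gamma\subset X(K)$ be finitely generated, and let $\Gamma_{\rm sat}$ be the group of points with a positive multiple in $\operatorname{End}_{\bar K}(X)\Gamma$. Over the field generated by all division points of $\Gamma$, the height has a positive lower bound outside $\Gamma_{\rm sat}$.

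### Previous results

The field $K^{\rm ab}$ has (B⁺), by Amoroso–Dvornicich, Amoroso–Zannier and Baker–Silverman [ADv, AZ, BS]. Habegger [Ha] proved Conjecture 2 for elliptic curves over $\mathbb Q$, using a supersingular prime. Sahu [Sah], building on work of Frey and Plessis, treated elliptic curves over fields with a real place.

Conjecture 1(b) is known when $a_p=0$ at a suitable prime $p$ with large residual image. This is due to Amoroso–Terracini [AT] for trivial nebentypus and to Piras [Pi] in general. Conti–Piras–Terracini [CPT] treated forms on $\Gamma_0(N)$ with rational coefficients that are supercuspidal at an odd prime, with further hypotheses in the locally induced case.

Conti–Terracini [CT] proved (B) for $p$-adic Lie extensions under three conditions: inertia is open in the decomposition group, a normal closure condition holds at every level, and a suitable central element exists. Conjecture 1(a) remained open.

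For Conjecture 3 with $X=\mathbb G_m$, the best result is that of Conti–Del Corso–Plessis–Terracini [CDPT], following Amoroso and Plessis. It allows division by a finite set $S$ of primes, provided that for all but one $p\in S$ the group $\Gamma$ consists of units at some place above $p$. The case $\Gamma=\langle 2,3\rangle$, $S=\{2,3\}$ is left open there.

### New results

Let $\rho:G_K\to \mathrm{GL}_n(\mathbb Q_p)$ be continuous, and let $\mathfrak g$ be the Lie algebra of its image. Call $\rho$ **inertially generated** if $\mathfrak g$ is spanned by the Lie algebras of the images of the inertia groups at all places of $\bar K$ above $p$.

This condition is insensitive to finite extensions of $K$. The unramified Fontaine–Mazur conjecture predicts that it holds whenever $\rho$ ramifies at only finitely many places. Proposition 3.1 verifies it for solvable representations, for semisimple representations with distinct Hodge–Tate weights, and for abelian varieties satisfying the Mumford–Tate conjecture.

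**Theorem A.** *Let $S$ be a finite set of primes. For each $p\in S$ let $\rho_p$ be an inertially generated $p$-adic representation of $G_K$. Let $\Omega$ be the compositum of $K^{\rm ab}$ and the fields $K(\rho_p)$.*

*(i) For each $X$ there are $c>0$ and a finite extension $K'/K$ such that every point of $X(\Omega)$ of height less than $c$ has a positive multiple in $X(K')$.*

*(ii) If the $\rho_p$ are semisimple, then $\Omega$ has (B⁺).*

The numbers $2^{1/p^n}$ show that the exceptional points in (i) do occur.

**Corollary B.** *Conjecture 1(a) is true. More generally, the compositum of $\mathbb Q^{\rm ab}$ with finitely many fields $\mathbb Q(\rho_{f,\lambda})$ has (B⁺). So does $K^{\rm ab}(A[m^\infty])$, for every $m\ge1$ and every $A/K$ satisfying the Mumford–Tate conjecture. This includes every elliptic curve over every number field.*

**Theorem C.** *The following fields have (B⁺).*

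*(a) $K^{\rm ab}(A_{\rm tors})$, where $A/K$ is an abelian variety with potentially good supersingular reduction at some finite place.*

*(b) $\mathbb Q^{\rm ab}(\hat\rho_f)$, where $f$ is a newform of weight at least $2$ and level $N$, and there is a prime $p$ such that either $p\nmid N$ and $a_p=0$, or $f$ is supercuspidal at $p$.*

There is no condition on the dimension, the prime, the coefficient field, the nebentypus or the residual image.

**Theorem D.** *Let $X$ be $\mathbb G_m$ or an abelian variety satisfying the Mumford–Tate conjecture. Let $\Gamma\subset X(K)$ be finitely generated and let $S$ be a finite set of primes. Let $\Omega$ be generated over $K^{\rm ab}$ by all points $P$ with $mP\in\Gamma$ for some $m\geq1$ whose prime factors lie in $S$. Then the height has a positive lower bound on $X(\Omega)\setminus\Gamma_{\rm sat}$.*

We do not prove Conjectures 1(b), 2 and 3 in full, because the constants in Theorems A and D depend on $S$. For the Weil height, however, Conjectures 1(b) and 2 hold up to an arbitrarily small power of the degree.

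**Theorem E.** *Let $\Omega$ be $K(A_{\rm tors})$ for any abelian variety $A/K$, or $\mathbb Q(\hat\rho_f)$ for any newform $f$. For every $\epsilon>0$ there is $c>0$ such that*
$$h(\alpha)\ge c\,[\mathbb Q(\alpha):\mathbb Q]^{-\epsilon}$$
*for all $\alpha\in\Omega^\times$ that are not roots of unity. In particular, Lehmer's conjecture holds in $\Omega$.*

### Method

As in [Ha], we compare a point $P$ with $\sigma P$ for some $\sigma$ deep in wild inertia. As in [CT, CPT], Sen's theorem shows that the two points are $p$-adically close. The difficulty is that $\sigma P-P$ may be torsion, and those papers handle this with a central element.

Our new tool replaces the central element. The torsion cocycles arising at all levels of the tower are controlled by a single finite-dimensional representation (Lemma 2.3). This representation is killed by elements of the integral group ring that have bounded length and do not kill the given point (Lemma 2.2).

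## 2. The descent theorem

We write $X$ additively and denote by $\bar P$ the class of $P$ in $X(\bar K)\otimes\mathbb Q$. Put $\|P\|=h(P)$ for $\mathbb G_m$, and $\|P\|=\hat h(P)^{1/2}$ for abelian varieties. This defines a Galois-invariant norm on $X(\bar K)\otimes\mathbb Q$.

Let $\Omega/K$ be Galois with group $G$, and put $\mathcal V=X(\Omega)\otimes\mathbb Q$. For $u=\sum a_g g\in\mathbb Z[G]$ put $|u|=\sum|a_g|$. Then $\|uP\|\le|u|\,\|P\|$.

Call a place $v\mid p$ of $K$ *analytic* if the wild inertia groups above $v$ lie in a closed normal subgroup $R$ of $G$ that is a $p$-adic Lie group. Let $\mathfrak n_v\subset\operatorname{Lie}R$ be the span of their Lie algebras. It is stable under $G$, hence an ideal.

**Theorem 2.1.** *Let $\Sigma$ be a finite set of analytic places. If $X$ is an abelian variety, assume that it is semistable at $\Sigma$. Assume also:*

$(*)$ *$X(M)$ has (B) for every Galois subextension $M/K$ of $\Omega$ whose wild inertia groups above $\Sigma$ are finite.*

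*Then the following hold.*

*(i) There are $c>0$ and a finite extension $K'/K$ such that every $P\in X(\Omega)$ with $\|P\|<c$ has a positive multiple in $X(K')$.*

*(ii) If for each $v\in\Sigma$ the image of $G$ in $\mathrm{GL}(\mathfrak n_v)$ has semisimple (possibly zero) Lie algebra, then $X(\Omega)$ has (B).*

We use the correspondence between uniform pro-$p$ groups and powerful Lie lattices, together with the following fact [DDMS, Theorems 3.8, 3.10, 4.5].

**(U)** Every closed subgroup of a uniform pro-$p$ group of dimension $d$ has a normal uniform subgroup of index at most $p^{\kappa(d)}$, where $\kappa(d)$ depends only on $d$.

### 2.1. Short annihilators

**Lemma 2.2.** *Let $r:G\to\mathrm{GL}(U)$ be a continuous finite-dimensional representation over $\mathbb Q_p$. For every sufficiently small open normal subgroup $G_0$ there is a constant $C$ with the following property. Let $\mathcal M$ be a discrete $\mathbb Q[G]$-module and $0\ne x\in\mathcal M$. Suppose that*

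*(a) $\mathcal M^{G_0}=0$, or (b) $U|_{G_0}$ has no trivial composition factor.*

*Then there is $u\in\mathbb Z[G]$ with $|u|\le C$, $uU=0$ and $ux\ne0$.*

*Proof.* Take any $G_0$ acting trivially modulo $p^2$ on a stable lattice. Let $\mathcal A\subset\operatorname{End}U$ be the $\mathbb Q_p$-span of $r(G_0)$. This algebra contains the Lie algebra $\mathfrak a$ of $r(G_0)$. Put $J=\mathcal A\mathfrak a$. For $g\in G_0$ and $y=\log r(g)$ we have
$$r(g)-1=(1+y/2!+y^2/3!+\cdots)\,y\in J.$$

Choose $g_1,\dots,g_s\in G_0$ with $J=\sum_i r(g_i)\mathfrak a$. The analytic map
$$r(G_0)^s\to J,\qquad (h_i)\mapsto\sum_i\bigl(h_i-r(g_i)\bigr)$$
is a submersion at the point $(r(g_i))$. Hence every element of some neighbourhood of $0$ in $J$ equals $r(z)$ for some $z\in\mathbb Z[G]$ with $|z|\le2s$.

Let $a>2s$ be a power of $p$ so large that this neighbourhood contains $a(r(\tau)-1)$ for all $\tau\in G_0$, and also contains $a\cdot1$ if $1\in J$. Thus $a$ is small $p$-adically and large as a real number.

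The group $G$ acts on $\mathbb Q[G]x$ through a finite quotient. Fix an invariant Euclidean norm $|\cdot|$ on this space.

In case (a), the average of $\tau x$ over $G_0$ is zero, so $|\tau x-x|\ge|x|$ for some $\tau\in G_0$. Choose $z$ as above with $r(z)=a(r(\tau)-1)$, and put $u=a(\tau-1)-z$.

In case (b), note that $G_0$ acts trivially on the left module $\mathcal A/J$, which is a subquotient of $\operatorname{End}U\cong U^{\dim U}$. So $J=\mathcal A$. Choose $z$ as above with $r(z)=a$, and put $u=a-z$.

In both cases $uU=0$, $|u|\le2a+2s$, and $|ux|\ge(a-2s)|x|>0$. ∎

### 2.2. Torsion cocycles

Fix $v\in\Sigma$ above $p$ and a place $w$ of $\bar K$ above $v$. Let $W\subset G$ be the wild inertia group at $w$, with Lie algebra $\mathfrak w$. Put
$$T=\varprojlim X(\Omega)[p^m],\qquad V=T\otimes\mathbb Q\subset V_pX,\qquad U_v=\operatorname{Hom}(\mathfrak n_v,V).$$
Then $V/T$ is the maximal divisible subgroup of $X(\Omega)[p^\infty]$, and it has finite index.

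Take a characteristic open uniform subgroup of $R$, intersect its Lie lattice with $\mathfrak n_v$, and multiply by a high power of $p$. This gives a $G$-stable lattice $\Lambda\subset\mathfrak n_v$ and uniform groups $N_n=\exp(p^n\Lambda)$, normal in $G$. If the power of $p$ is high enough, the following hold for all $n\ge0$.

* **(N1)** $[\Lambda,\Lambda]\subset p^2\Lambda$ and $\Lambda T\subset p^2T$. Also $\exp x\equiv\exp y \bmod N_n$ if and only if $x\equiv y\bmod p^n\Lambda$.
* **(N2)** $W_n:=W\cap N_n$ equals $\exp(p^n(\Lambda\cap\mathfrak w))$.
* **(N3)** $N_{n+b_0}$ lies in the closed subgroup generated by the conjugates of $W_n$, where $b_0$ is independent of $n$.
* **(N4)** $N_0$ acts trivially on the prime-to-$p$ torsion of $X(\Omega)$.

The first two are standard. For (N3), choose a basis $x_1,\dots,x_d$ of $\mathfrak n_v$ from the conjugates of $\Lambda\cap\mathfrak w$. It spans a lattice $\Lambda'\supset p^{b_0}\Lambda$. For large $n$ the lattice $p^n\Lambda'$ is powerful, so $\exp(p^n\Lambda')$ is a uniform group, topologically generated by the $\exp(p^nx_i)$. Rescaling $\Lambda$ gives (N3). By semistability, wild inertia acts trivially on prime-to-$p$ torsion, so (N3) and a further rescaling give (N4).

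**Lemma 2.3.** *There is $e\ge0$ with the following property. If $P\in X(\Omega)$, if $\bar P$ is fixed by $N_n$, and if $u\in\mathbb Z[G]$ kills $U_v$, then the point $p^euP$ is fixed by $N_{n+e}$.*

*Proof.* Choose $e\ge\kappa(\dim V+\dim\mathfrak n_v)$ such that $p^eX(\Omega)[p^\infty]\subset V/T$.

The map $\xi(\sigma)=p^e(\sigma P-P)$ is a continuous torsion-valued cocycle on $N_n$. By (N4) its prime-to-$p$ part is a homomorphism from a pro-$p$ group, and so vanishes. Thus $\xi$ takes values in $p^{-m}T/T$ for some $m$.

By (N1), $p^{-m}T\rtimes N_n$ is a uniform group with Lie lattice $p^{-m}T\rtimes p^n\Lambda$. Its exponential map is
$$\exp(t,x)=(\Phi(x)t,\ \exp x),\qquad \Phi(x)=\sum_{j\ge0}\frac{x^j}{(j+1)!}\in\operatorname{End}V.$$
The cocycle relation says that $H=\{(t,\sigma): t\bmod T=\xi(\sigma)\}$ is a closed subgroup.

By (U), $H$ has a uniform subgroup $H'$ containing all $p^e$-th powers of elements of $H$. Then $\log H'$ is a $\mathbb Z_p$-module whose projection to $\mathfrak n_v$ contains $p^{n+e}\Lambda$. Choose a linear section $x\mapsto(\eta(x),x)$ over this free module. We obtain $\eta\in U_v$ with
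$$\xi(\exp x)=\Phi(x)\,\eta(x)\bmod T\qquad(x\in p^{n+e}\Lambda).$$

For $g\in G$, the cocycle attached to $gP$ is $\sigma\mapsto g\,\xi(g^{-1}\sigma g)$. It is given by the same formula with $g\eta$ in place of $\eta$. By additivity, the cocycle attached to $uP$ is given on $N_{n+e}$ by $u\eta=0$. ∎

### 2.3. Ramification and heights

Write $|\cdot|$ for the absolute value at $w$, with $|p|=1/p$. For $0<\theta<1$, let $X(\theta)$ be the set of points of the formal group of $X$ at $v$ whose coordinates have absolute value at most $\theta$. For an abelian variety we use the formal group of the Néron model. For $\mathbb G_m$, $X(\theta)=\{x:|x-1|\le\theta\}$.

We use **Sen's theorem** [Sen1] in the following form (see also [CPT, §2]). Let $F$ be a complete discretely valued field of characteristic $0$, with perfect residue field of characteristic $p$ and absolute ramification index $e_F$. Let $W$ be the Galois group of an infinite totally ramified $p$-adic Lie extension of $F$, with a Lie filtration $(W_n)$ as in (N2). Then the upper ramification groups satisfy
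$$W^{ne_F+a}\subset W_n\subset W^{ne_F-a}$$
for some constant $a$ and all large $n$.

**Lemma 2.4.** *For each $b\geq 1$ there is $\theta<1$ such that $\sigma P-P\in X(\theta)$ for all large $n$, all $\sigma\in W_{n-b}$ and all $P\in X(\Omega^{N_n})$.*

*Proof.* If $W$ is finite, then $W_{n-b}=1$ and there is nothing to prove. Otherwise let $F$ be the completion of $K_v^{\rm ur}$, and put $L=F\Omega$. Then $\operatorname{Gal}(L/F)$ is the inertia group. It has the form $W\rtimes C$ with $C$ of order prime to $p$.

Since $\operatorname{Aut}W$ is virtually pro-$p$, an open subgroup of $C$ centralizes $W$. After a finite tame extension of $F$ we may therefore assume $\operatorname{Gal}(L/F)=W\times C$.

Apply Sen's theorem to $L^C/F$. Let $L_n=L^{W_n\times C}$, with Galois group $\Delta=W/W_n$ over $F$. Put
$$t=(n-b)e_F-a,\qquad b'=b+\lceil(2a+1)/e_F\rceil.$$
Then $\sigma\in W^t$, and $W^s\subset W_{n-b'}$ for $s\ge t-1$. The Herbrand function of $L_n/F$ therefore satisfies
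$$\psi(t)=\int_0^t[\Delta:\Delta^s]\,ds\ \ge\ [W:W_{n-b'}]=p^{-b'\dim W}\,[L_n:F].$$
As $\sigma$ lies in the lower ramification group $\Delta_{\psi(t)}$, a uniformizer $\pi$ of $L_n$ satisfies $|\sigma\pi/\pi-1|\le\theta$, where $\theta<1$ is independent of $n$.

The point $P$ is defined over a finite tame extension $L'$ of $L_n$ inside $L$. We have $L'=L_n(\varpi)$ with $\varpi^m=\pi$ and $p\nmid m$. Since $\sigma$ is wild, $\sigma\varpi/\varpi$ is a principal unit. Its $m$-th power is $\sigma\pi/\pi$, so $|\sigma\varpi/\varpi-1|\le\theta$. Since $\mathcal O_{L'}=\mathcal O_F[\varpi]$, it follows that
$$|\sigma x/x-1|\le\theta\qquad\text{for all }x\in L'^\times.\tag{1}$$
This proves the lemma for $\mathbb G_m$.

For an abelian variety we use Raynaud's uniformization [BL]. There is an extension $\tilde X$ of an abelian scheme by a split torus $\mathbb T$ over $\mathcal O_F$, with an equivariant surjection $\tilde X(L')\to X(L')$ that identifies the formal groups. Moreover $\tilde X(L')=\mathbb T(L')+\tilde X(\mathcal O_{L'})$, because integral points of the abelian scheme lift to $\tilde X$. By (1), $\sigma-1$ maps both summands into $X(\theta)$. ∎

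The next lemma is a form of the acceleration argument of [ADZ].

**Lemma 2.5.** *Given $\theta<1$ and $\delta>0$, there is $c>0$ with the following property. If $Q\in X(\bar K)$ is non-torsion and a proportion at least $\delta$ of its $K$-conjugates lie in $X(\theta)$, then $\|Q\|\ge c$.*

*Proof.* Embed $X$ in a projective space over $K$, with the origin at $(1:0:\dots:0)$. Points with $\|\cdot\|\le1$ have projective height at most some constant $C_0$.

We have $pX(\theta)\subset X(\max(\theta/p,\theta^2))$. Iterating, we see that for large $j$ the affine coordinates of all points of $p^jX(\theta)$ are bounded by some $\epsilon_j$, with $\epsilon_j\to0$.

Since $p^jQ\ne0$, one of its affine coordinates $y$ is nonzero. Counting only the places above $v$ gives
$$h(y)=h(1/y)\ge\frac{\delta}{[K:\mathbb Q]}\log\frac1{\epsilon_j}.$$
Fix $j$ so that the right side exceeds $C_0$. Then $\|p^jQ\|>1$, and we may take $c=p^{-j}$. ∎

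### 2.4. Proof of Theorem 2.1

Fix an open normal subgroup $G_0$ and a constant $C$ for which Lemma 2.2 applies to every $U_v$, $v\in\Sigma$. Recall that taking $G_0$-invariants is exact on discrete $\mathbb Q[G]$-modules.

**Step 1.** *For each $v\in\Sigma$ there are $n_v$ and $c_v>0$ such that $N_{n_v}$ fixes $\bar P$ whenever $P\in X(\Omega)$ and $\|P\|<c_v$.*

Let $n$ be least such that $N_n$ fixes $\bar P$, and suppose that $n$ is large. We show that $\|P\|$ is bounded below independently of $n$ and $P$.

Since $N_{n-1}\subset G_0$, the module $\mathcal V/\mathcal V^{N_{n-1}}$ has no nonzero $G_0$-invariants. Lemma 2.2(a) gives $u$ such that $|u|\le C$, $uU_v=0$, and $u\bar P$ is not fixed by $N_{n-1}$. By Lemma 2.3, the point $P'=p^euP$ is fixed by $N_{n+e}$.

Put $b=e+1+b_0$. By (N3), after replacing $P'$ by a conjugate, there is $\sigma\in W_{n+e-b}$ such that $Q=\sigma P'-P'$ is non-torsion.

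Let $G_b$ be the kernel of the action of $G$ on $\Lambda/p^b\Lambda$. It is open and independent of $n$. By (N1), each $g\in G_b$ commutes with $\sigma$ modulo $N_{n+e}$. Lemma 2.4 then gives
$$gQ=\sigma(gP')-gP'\in X(\theta)\qquad(g\in G_b).$$
Lemma 2.5, with $\delta=[G:G_b]^{-1}$, bounds $\|Q\|$ below. Since $\|Q\|\le2p^eC\|P\|$, Step 1 follows.

**Step 2.** Put $\mathcal V_0=\mathcal V^{G_0}$ in case (i), and $\mathcal V_0=0$ in case (ii). We claim that Lemma 2.2 applies to $\mathcal M=\mathcal V/\mathcal V_0$ and each $U_v$. In case (i), condition (a) holds.

In case (ii), each composition factor of $\mathfrak n_v|_{G_0}$ has determinant of finite order. Each composition factor of $V|_{G_0}$ has determinant of infinite order, because the Frobenius eigenvalues on $V_pX$ have complex absolute value greater than $1$. So the two modules have no factor in common. By Chevalley's theorem, tensor products of semisimple representations in characteristic $0$ are semisimple. Hence $U_v|_{G_0}$ has no trivial composition factor, and (b) holds.

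Now let $\|P\|<\min_v c_v$ and $\bar P\notin\mathcal V_0$. Apply Lemma 2.2 successively for each $v\in\Sigma$, and let $u$ be the product of the resulting elements. Then $|u|\le C^{|\Sigma|}$, the element $u$ kills every $U_v$, and $u\bar P\ne0$.

Let $H$ be the product over $v\in\Sigma$ of the corresponding normal subgroups $N_{n_v+e}$. By Step 1 and Lemma 2.3, there is an integer $m\geq1$, independent of $P$, such that $muP$ is fixed by $H$. The field $\Omega^H$ has finite wild inertia groups above $\Sigma$. By $(*)$, $\|muP\|$ is bounded below, and therefore so is $\|P\|$.

Thus every sufficiently small $P$ has $\bar P\in\mathcal V_0$. This proves (ii), and it proves (i) with $K'=\Omega^{G_0}$. ∎

## 3. $p$-adic representations

**Proof of Theorem A.** Enlarging $K$ preserves the hypotheses and enlarges $\Omega$. So for (B⁺) it suffices to treat $X(\Omega)$ with $X$ defined over $K$. We may also assume that $X$ is semistable and that each $G_p=\rho_p(G_K)$ is pro-$p$. We have
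$$G\subset\operatorname{Gal}(K^{\rm ab}/K)\times\prod_{p\in S}G_p .$$

Let $\Sigma$ be the set of places above $S$. For $v\mid p$, let $I_v^{\rm ab}$ be the inertia group of $K^{\rm ab}/K$, a quotient of $\mathcal O_v^\times$. The wild inertia groups above $v$ lie in $G\cap(I_v^{\rm ab}\times G_p)$, so $v$ is analytic.

The action of $G$ on $\mathfrak n_v$ factors through the adjoint representation of $G_p$. If $\rho_p$ is semisimple, then $\operatorname{Lie}G_p$ is reductive, and the hypothesis of Theorem 2.1(ii) holds.

It remains to check $(*)$. Let $M=\Omega^H$ be as in $(*)$. For $p\in S$, let $H_p$ be the closed subgroup generated by the intersections of $H$ with the wild inertia groups above $p$. Its image in $G_p$ is open, because $\rho_p$ is inertially generated. Its image in $G_{p'}$ is trivial for $p'\ne p$.

Consequently $HZ$ is open in $G$, where $Z=\bigcap_p\ker\rho_p$. The subgroup $Z$ is central in $G$. So $M$ is abelian over a number field, and $X(M)$ has (B) by [AZ, BS]. ∎

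**Proposition 3.1.** *A $p$-adic representation $\rho$ of $G_K$ is inertially generated in each of the following cases.*

*(a) Its Lie algebra $\mathfrak g$ is solvable.*

*(b) All its composition factors are inertially generated.*

*(c) It is a semisimple representation into $\mathrm{GL}_n(E)$, with $E/\mathbb Q_p$ finite, and at some place above $p$ it is Hodge–Tate with $n$ distinct weights for some embedding $E\to\mathbb C_p$.*

*(d) It is $V_pA$, where $A$ satisfies the Mumford–Tate conjecture.*

*Proof.* Let $\mathfrak n\subset\mathfrak g$ be the ideal spanned by inertia above $p$. A nonzero abelian quotient of $\mathfrak g/\mathfrak n$ would give a $\mathbb Z_p$-extension of a number field that is unramified above $p$. Such an extension is unramified everywhere, which contradicts class field theory.

So if $\mathfrak n\ne\mathfrak g$, there is a non-abelian simple quotient $\mathfrak s$ of $\mathfrak g$ in which $\mathfrak n$ vanishes. This excludes (a).

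(b) Let $\mathfrak k_i$ be the kernels of $\mathfrak g$ on the composition factors. If all of them mapped onto $\mathfrak s$, so would their intersection, since $[\mathfrak s,\mathfrak s]=\mathfrak s$. But that intersection is nilpotent. Hence $\mathfrak s$ is a quotient of some $\mathfrak g/\mathfrak k_i$. This is impossible, because $\mathfrak n$ maps onto $\mathfrak g/\mathfrak k_i$.

In cases (c) and (d), $\mathfrak g$ is reductive. We may then regard $\mathfrak s$ as an ideal of $\mathfrak g$ commuting with $\mathfrak n$. It commutes with an open subgroup of each inertia group above $p$, and so it preserves the Hodge–Tate decompositions.

(c) For the given embedding the decomposition is a sum of $n$ lines. So $\mathfrak s$ is abelian, a contradiction.

(d) Here $\mathfrak g=\operatorname{Lie}\mathbf M\otimes\mathbb Q_p$, where $\mathbf M$ is the Mumford–Tate group. Let $[\mu]$ be the conjugacy class over $\overline{\mathbb Q}$ of the Hodge cocharacter. By Deligne and Blasius [De, Bl], Hodge classes on abelian varieties are absolute and are compatible with the $p$-adic comparison isomorphisms. Hence the Hodge–Tate cocharacter at the place given by $\iota:\overline{\mathbb Q}\to\mathbb C_p$ lies in $\iota[\mu]$.

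The cocharacter $\mu$ is nontrivial on each $\mathbb Q$-simple factor of $\mathbf M^{\rm ad}$, and Galois permutes the geometric factors of each one transitively. So for some $\iota$ the Hodge–Tate cocharacter does not centralize $\mathfrak s$, a contradiction. (A similar argument appears in [KM].) ∎

**Proof of Corollary B.** In weight $1$ the image is finite. In weight $k\ge2$, the representation $\rho_{f,\lambda}$ is irreducible [Ri] and has Hodge–Tate weights $0$ and $k-1$ [Fa2]. The representation $V_pA$ is semisimple [Fa1]. Apply Proposition 3.1 and Theorem A(ii). ∎

## 4. Adelic representations

**Lemma 4.1.** *Let $M/K$ be Galois. Suppose that at some finite place $v$ the inertia group is finite and the decomposition group is finite modulo the centre of $\operatorname{Gal}(M/K)$. Then $X(M)$ has (B).*

*Proof.* For $\mathbb G_m$ this is a case of [ADZ, Theorem 1.5]. Let $X$ be an abelian variety. After a finite extension of $K$, we may assume that $X$ is semistable, $v$ is unramified in $M$, and the Frobenius $\phi$ is central.

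Let $m$ be the order of the geometric component group of the Néron model at $v$. The identity component of the special fibre is semi-abelian. Its Frobenius endomorphism is therefore killed by some $\chi\in\mathbb Z[t]$ whose roots all have absolute value greater than $1$.

Let $P\in X(M)$ be non-torsion, and put $Q=m\chi(\phi)P$. No root of $\chi$ is a root of unity, so $Q$ is non-torsion. Since $\phi$ is central, every conjugate of $Q$ reduces to zero. As $v$ is unramified, every conjugate lies in $X(|\pi_v|)$, where $\pi_v$ is a uniformizer of $K_v$. Lemma 2.5 bounds $\|Q\|$ below, and hence $\|P\|$. ∎

**Lemma 4.2.** *Let $F/\mathbb Q_p$ be finite, and let $Y$ be a crystalline representation of $G_F$. If some positive power of $\varphi$ is the identity on $D_{\rm cris}(Y)$, then the image of inertia is open in the image of $G_F$.*

*Proof.* Let $\mathbf I\subset\mathbf D$ be the Zariski closures of the two images. A faithful representation $Y'$ of $\mathbf D/\mathbf I$ is unramified and lies in the Tannakian category generated by $Y$. So $\varphi$ has finite order on $D_{\rm cris}(Y')$.

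For an unramified representation, the linearized crystalline Frobenius is conjugate to geometric Frobenius after extension of scalars. Hence $\mathbf D/\mathbf I$ is finite. Finally, for a Hodge–Tate representation the image of inertia is open in $\mathbf I(\mathbb Q_p)$, by a theorem of Sen [Sen2; Se1]. ∎

**Proof of Theorem C.** Let $(V_\lambda)$ be the family of rational Tate modules of $A$, or the family of representations attached to $f$. Let $E_\lambda$ be the coefficient fields.

After enlarging the base field $K$, there is a place $v\mid p$ with the following two properties.

* For $\lambda\nmid p$, the group $G_{K_v}$ acts on $V_\lambda$ by an unramified scalar character.
* For $\lambda\mid p$, $V_\lambda$ is crystalline at $v$ and a power of $\varphi$ is scalar.

In case (a) this holds because a power of the Frobenius endomorphism of a supersingular abelian variety is an integer.

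In case (b), consider the local Langlands parameter of $f$ at $p$. Either it is irreducible, or it is unramified with Frobenius of trace zero. In both cases it becomes unramified and scalar over a finite extension of $\mathbb Q_p$. It describes $V_\lambda$ at $p$ for all $\lambda$, by Carayol [Ca] for $\lambda\nmid p$ and Saito [Sai] for $\lambda\mid p$. Frobenius semisimplicity is automatic in both cases.

Both properties persist when $K$ is enlarged further. So it suffices to treat $X(\Omega)$, where $X/K$ is semistable and $\Omega$ is the compositum of $K^{\rm ab}$ and all the $K(V_\lambda)$.

Let $I\subset D\subset G$ be the inertia and decomposition groups at a place above $v$, and put $\rho_p=\bigoplus_{\lambda\mid p}V_\lambda$. The group $I$ lies in the normal $p$-adic Lie subgroup $G\cap(I_v^{\rm ab}\times\rho_p(G_K))$. So $v$ is analytic, and wild inertia is open in $I$. Since $\rho_p$ is semisimple, the hypothesis of Theorem 2.1(ii) holds for $\Sigma=\{v\}$.

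It remains to check $(*)$. Let $D_0$ be the kernel of the action of $D$ on $Y=\bigoplus_{\lambda\mid p}\operatorname{End}_{E_\lambda}V_\lambda$. It acts by scalars on every $V_\lambda$, so it is central in $G$. By Lemma 4.2, $D_0I$ is open in $D$.

For any $M$ as in $(*)$, the image of $I$ in $\operatorname{Gal}(M/K)$ is finite. Hence the image of $D$ is finite modulo the centre, and Lemma 4.1 gives $(*)$. ∎

## 5. Rémond's conjecture

**Proof of Theorem D.** We may assume that all endomorphisms of $X$ are defined over $K$. Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma$, and put $\Gamma'=\operatorname{End}(X)\Gamma$.

The field of $p$-power division points of $\Gamma$ is cut out by an extension of $\mathbb Q_p^r$ by $V_pX$. This representation is inertially generated, by Proposition 3.1. By Theorem A(i), there is a finite extension $K'/K$ inside $\Omega$ such that $G'=\operatorname{Gal}(\Omega/K')$ fixes $\bar P$ for every sufficiently small $P\in X(\Omega)$. Fix such a $P$.

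Put $\Omega_1=K'K^{\rm ab}(X[p^\infty]:p\in S)$. By Theorem A(ii), the non-torsion points of $X(\Omega_1)$ have norm at least some $c_1>0$.

Choose compatible $p^j$-th division points $\gamma_{i,p^j}$ of the $\gamma_i$. Kummer theory identifies $G_1=\operatorname{Gal}(\Omega/\Omega_1)$ with $\prod_{p\in S}Y_p$, where $Y_p\subset(T_pX)^r$ is a $G'$-stable submodule.

Consider the torsion-valued cocycle $\xi(\sigma)=\sigma P-P$ on $G'$. Its prime-to-$S$ part is a coboundary on the pro-$S$ group $G_1$. After changing $P$ by a torsion point, we may assume that this part vanishes on $G_1$. For $p\in S$, the $p$-part of $\xi$ restricts to a $G'$-equivariant homomorphism
$$\xi_p:Y_p\to V_pX/T_pX .$$

The image of $\operatorname{Hom}_{G'}(Y_p,V_pX)$ in $\operatorname{Hom}_{G'}(Y_p,V_pX/T_pX)$ is the maximal divisible subgroup, and so has finite index. Thus there is $m\geq1$, independent of $P$, such that each $m\xi_p$ lifts to an equivariant map $Y_p\to V_pX$.

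By Faltings [Fa1], $V_pX$ is semisimple with commutant $\operatorname{End}(X)\otimes\mathbb Q_p$. For $\mathbb G_m$ this is obvious. So the lift extends to $(V_pX)^r$, and modulo $T_pX$ it is given on $Y_p$ by
$$(y_i)\mapsto\sum_i p^{-j}\psi_i(y_i)$$
for some $j\geq0$ and some $\psi_i\in\operatorname{End}(X)$. This is the cocycle of the point $\sum_i\psi_i(\gamma_{i,p^j})$. Summing these points over $p\in S$, we find $\gamma\in\Gamma_{\rm sat}$ with
$$P_1=mP-\gamma\in X(\Omega_1).$$

We finish with a box principle argument due to Rémond. There is $q_0$, depending only on $\Gamma'$ and $c_1$, such that $\|q\gamma-\gamma_0\|<c_1/2$ for some $1\le q\le q_0$ and some $\gamma_0\in\Gamma'$. Then $qP_1+\gamma_0\in X(\Omega_1)$, and
$$\|qP_1+\gamma_0\|<q_0m\|P\|+c_1/2 .$$
If $\|P\|<c_1/(2q_0m)$, this point is torsion. Hence $P\in\Gamma_{\rm sat}$. ∎

## 6. Arbitrary torsion fields

We now prove Theorem E. The idea of applying the Amoroso–David theorem to independent Galois conjugates comes from Amoroso–Masser [AM].

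**Lemma 6.1.** *Let a closed subgroup $H\subset\mathrm{GL}_n(\mathbb Z_\ell)$ act continuously and transitively on a set with at most $D$ elements, where $D\ge2$. Then its image has order at most $D^{C}$, where $C$ depends only on $n$.*

*Proof.* Suppose $\ell\le D$. Apply (U) to $H\cap(1+\ell^2M_n(\mathbb Z_\ell))$. This gives a uniform subgroup of $H$ of index at most $\ell^{2n^2+\kappa(n^2)}$. It is a product of at most $n^2$ procyclic pro-$\ell$ groups. Each of these has image of order at most $D$, and the bound follows.

Suppose $\ell>D$. Then a Sylow pro-$\ell$ subgroup of $H$ acts trivially. By the Frattini argument and the Schur–Zassenhaus theorem, some finite subgroup of $H$ has the same image as $H$. By Jordan's theorem, that subgroup has an abelian subgroup of index at most $J=J(n)$. The abelian subgroup has at most $J$ orbits, and it acts on each through a group of order at most $D$. So the image has order at most $JD^J$. ∎

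**Proof of Theorem E.** Forms of weight $1$ and CM forms are covered by [AZ]. In the other cases, adjoin all roots of unity to $\Omega$ and enlarge the base field $K$. We may then assume that $G=\operatorname{Gal}(\Omega/K)$ has two properties.

* **(G1)** $G=\prod_\ell G_\ell$, where $G_\ell$ is closed in $\mathrm{GL}_n(\mathbb Z_\ell)$ and $n$ is fixed.
* **(G2)** There is $m\ge1$ such that, for every $t\in\hat{\mathbb Z}^\times$, some central element of $G$ acts on the roots of unity by $t^m$.

For abelian varieties these follow from Serre's theorems on independence [Se2] and on homotheties [Wi, Théorème 3], together with the Weil pairing. For non-CM newforms they follow from Loeffler's open image theorem [Lo] for $\hat\rho_f$ paired with the cyclotomic character.

We continue to write $\Omega^\times$ additively. Take $t_2=3$ and $t_\ell=2$ for odd $\ell$, and let $\tau$ be given by (G2). The central element
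$$u=(\tau-2^m)(\tau-3^m)\in\mathbb Z[G]$$
kills all roots of unity. It is injective on $\mathcal V$, because $\tau$ has finite order on each vector.

Put $\beta=u\alpha$ and $D=\max(2,[\mathbb Q(\alpha):\mathbb Q])$. Then $\beta$ is non-torsion, it has at most $D$ conjugates over $K$, and $h(\beta)\le|u|\,h(\alpha)$. If $g$ fixes $\bar\beta$, then it fixes $\bar\alpha$, so $g\beta-\beta=u(g\alpha-\alpha)=0$. Thus $\beta$ and $\bar\beta$ have the same stabilizer.

Fix $k\ge2$, and let $B$ bound the orders of the finite subgroups of $\mathrm{GL}_{k-1}(\mathbb Q)$. If $\dim\mathbb Q[G]\bar\beta<k$, then $[K(\beta):K]\le B$, and Northcott's theorem bounds $h(\beta)$ below.

Otherwise, let $\ell$ be the least prime for which the orbit of $\bar\beta$ under $G_{\le\ell}=\prod_{\ell'\le\ell}G_{\ell'}$ spans a space of dimension at least $k$. Consider three subgroups:

* the kernel of $G_{<\ell}$ on the orbit $G_{<\ell}\beta$, which has index at most $B$ by the minimality of $\ell$;
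* the kernel of $G_\ell$ on $G_\ell\beta$, which has index at most $D^C$ by Lemma 6.1;
* the stabilizer of $\beta$ in $G_{>\ell}$, which has index at most $D$.

Each of them fixes $\beta$ and is normalized by $G_{\le\ell}$. So their product fixes every element of $G_{\le\ell}\beta$. We obtain $k$ multiplicatively independent conjugates of $\beta$ in a number field of degree $\Delta\le[K:\mathbb Q]BD^{C+1}$.

By Amoroso–David [AD, Théorème 1.6], the product of the heights of $k$ multiplicatively independent elements of such a field is at least $c(k)\Delta^{-1}(\log3\Delta)^{-a(k)}$, for positive constants $c(k)$ and $a(k)$. Hence
$$h(\beta)\ge c'D^{-2(C+1)/k},$$
where $c'>0$ depends only on $k$ and $\Omega$. The constant $C$ does not depend on $k$, so taking $k\ge2(C+1)/\epsilon$ completes the proof. ∎
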